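\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[The amoeba formula with on-site disorder]{The amoeba formula for the eigenvalues of non-Hermitian lattice operators with on-site disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
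\keywords{Toeplitz matrices, non-Hermitian skin effect, Ronkin function, Brown measure, Hamilton--Jacobi PDEs}

\begin{abstract}
We consider a translation-invariant, finite-range operator on $\Z^d$ with matrix-valued symbol $h$, not assumed self-adjoint. We restrict it to a domain of size $L$ and add a random on-site potential of strength $\delta$. We ask for the limiting eigenvalue distribution, which in general is not the Brown measure of the operator on $\Z^d$.

When $\delta$ tends to zero, but not too fast, we show that the log potential of the limit is the infimum of the Ronkin function of $\det(h-z)$, whatever the shape of the domain. This proves, in the presence of arbitrarily weak disorder, the amoeba formula conjectured by Wang, Song, and Wang. Under a nondegeneracy condition the admissible range is $\log(1/\delta)=o(L)$, which is optimal. For fixed $\delta$, we obtain the same formula with a twisted Fuglede--Kadison determinant in place of the Ronkin function. We also treat disorder confined to a boundary layer.

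The proofs adapt the Hamilton--Jacobi analysis of the regularized log potential (following Driver, Hall, and Kemp, and Eaknipitsari and Hall), using separate regularization variables at each lattice site.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Lattice operators with open boundary conditions and their eigenvalues}

In \cite{SS}, Schmidt and Spitzer located the eigenvalues of large banded Toeplitz matrices without assuming self-adjointness. Hirschman \cite{Hir} then found the limiting distribution, and Widom \cite{Wid} treated block matrices. The limit is usually not the distribution of the symbol on the unit circle, which is the Brown measure \cite{Br} of the corresponding operator on $\Z$. Indeed, conjugation by $e^{\mu x}$ preserves the eigenvalues of the finite matrix but moves the symbol to a circle of another radius. In physics, this sensitivity to boundary conditions is called the non-Hermitian skin effect \cite{YW}. Random tridiagonal matrices, including the model of Hatano and Nelson \cite{HN}, were analyzed by Goldsheid and Khoruzhenko \cite{GK1,GK2}.

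To describe the problem in $d$ dimensions, fix matrices $h_k\in M_q(\C)$, $k\in\Z^d$, all but finitely many of them zero. Define an operator $H$ on $\ell^2(\Z^d;\C^q)$ and its symbol $h$ by
\[
H(x,y)=h_{x-y},\qquad h(\beta)=\sum_k h_k\beta_1^{k_1}\cdots\beta_d^{k_d}.
\]
For $\Omega\subset\R^d$, let $\Omega_L=\{x\in\Z^d:x/L\in\Omega\}$. We write $H_{\Omega_L}$ for the compression of $H$ to these sites; this is the operator with \emph{open boundary conditions}. When $d\geq2$, the transfer matrices used in one dimension no longer have bounded size, and the spectrum can depend on the shape of $\Omega$ \cite{ZYF,XXH}.

Wang, Song, and Wang \cite{WSW} proposed that there is nevertheless a universal answer. Consider the Ronkin function
\begin{equation}\label{ronkin}
R_0(z,\mu)=\int_{[0,2\pi]^d}\log\bigl|\det\bigl(h(e^{\mu+i\theta})-z\bigr)\bigr|\,\frac{d\theta}{(2\pi)^d},\qquad\mu\in\R^d,
\end{equation}
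and set
\begin{equation}\label{amoeba}
\Phi_0(z)=\inf_{\mu\in\R^d}R_0(z,\mu),\qquad \nu_0=\frac1{2\pi q}\Delta\Phi_0 .
\end{equation}
Their \emph{amoeba formula} says that the limiting eigenvalue distribution is $\nu_0$. They derived it from a Szeg\H{o}-type theorem at points $z$ where some twist $\mu$ makes the determinant in \eqref{ronkin} nonvanishing with zero winding numbers. Such points lie outside the support of $\nu_0$. At the other points the formula is a conjecture, supported by simulations. It is meant to hold generically: in exceptional cases, a small amount of local disorder should restore it. See also \cite{XXH}. We are not aware of a proof for $d\geq 2$.

Small random perturbations of non-normal matrices have been studied extensively, but mostly for noise that fills the whole matrix. \'Sniady \cite{Sn} showed that such noise produces the Brown measure, and Basak, Paquette, and Zeitouni \cite{BPZ} and Sj\"ostrand and Vogel \cite{SV} proved this for Toeplitz matrices with polynomially small noise. The Brown measure corresponds to $\mu=0$ in \eqref{ronkin}. On-site noise behaves differently, because it commutes with $e^{\mu\cdot x}$.

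In this paper, we prove the amoeba formula for weak on-site disorder, in every dimension and for any number $q$ of bands. We then find the limit for disorder of any fixed strength. The following assumptions are in force throughout.

\begin{assumption}\label{standing}
\begin{enumerate}
\item Every vector in $\Z^d$ is a sum of vectors $k$ with $h_k\neq0$.
\item The set $\Omega$ is nonempty, bounded, open, and connected, and its boundary has Lebesgue measure zero.
\item The disorder $\Xi$ is block diagonal, with one $q\times q$ block at each site. The entries of the blocks are independent copies of a bounded random variable $\xi$ such that, for some $\kappa\in(0,1)$,
\[
K:=\sup_{w\in\C}\E|\xi-w|^{-\kappa}<\infty .
\]
\end{enumerate}
\end{assumption}

The last condition holds if $\xi$ has a bounded density on $\R$ or on $\C$.

\subsection{The case of weak disorder}

We now outline the argument. Let $Y$ be the compression of $H+\delta\Xi-z$. For a real function $\varphi$ on $\Z^d$, which we call a \emph{gauge}, put $Y^\varphi=e^\varphi Ye^{-\varphi}$ and consider the regularized log potential
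\[
S(\varphi,\eps)=\log\det\bigl((Y^\varphi)^*Y^\varphi+\eps^2\bigr).
\]
At $\eps=0$, this equals $\log|\det Y|^2$ for every $\varphi$. For $\eps>0$, it depends on $\varphi$ and is an upper bound for $\log|\det Y|^2$. Linear gauges $\varphi(x)=\mu\cdot x$ therefore give the upper bound in \eqref{amoeba}. The whole difficulty is the lower bound.

Our starting point is the method of Eaknipitsari and Hall \cite{EH}, which builds on work of Driver, Hall, and Kemp \cite{DHK} and Ho and Zhong \cite{HZ}. In that method, the regularized log potential of a free Brownian motion satisfies a Hamilton--Jacobi PDE. One reaches the unregularized potential by following a characteristic curve that ends at $\eps=0$. We use the same plan at finite size, with the variance of an auxiliary on-site noise as the time. There are now two regularization variables $u_x$ and $v_x$ at each site, and the logarithm $\mathcal S$ of the averaged regularized determinant satisfies
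\begin{equation}\label{introPDE}
\frac{\partial\mathcal S}{\partial t}\geq\sum_x\frac{\partial\mathcal S}{\partial u_x}\frac{\partial\mathcal S}{\partial v_x}.
\end{equation}
The product $u_xv_x$ plays the role of $\eps^2$, and the ratio $v_x/u_x$ is a gauge. The curves used in \cite{EH} stay at $\eps=0$ and exist only outside the support. Ours start at $\eps>0$ and exist for every $z$, but we have no control of the gauge at which they start. The outcome is that, up to a small error,
\begin{equation}\label{introLower}
\log|\det Y|^2\geq\inf_\varphi S(\varphi,\eps),
\end{equation}
where $\eps$ is a small multiple of $\delta$ and the infimum is over \emph{all} gauges.

The second stage is to show that, to leading order, no gauge does better than the best linear one. We smooth $\varphi$, using the convexity of $S$, and cut the domain into cubes on which the smoothed gauge is almost affine. This leads to our first result.

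\begin{theorem}[Weak disorder]\label{weak}
Let $\delta_L>0$ tend to zero, and assume one of the following.
\begin{enumerate}
\item[(a)] $\log(1/\delta_L)=o(\sqrt L)$.
\item[(b)] $\log(1/\delta_L)=o(L)$, and $0$ is in the interior of the Newton polytope of $\det(h(\beta)-z)$, viewed as a Laurent polynomial in $\beta$ with coefficients in $\C[z]$.
\end{enumerate}
Then $\nu_0$ is a probability measure, and the empirical eigenvalue distribution of $(H+\delta_L\Xi)_{\Omega_L}$ converges weakly to $\nu_0$, in probability.
\end{theorem}

When $q=1$, the polytope condition follows from Assumption \ref{standing}. In Section \ref{sharp.sec}, we show that $o(L)$ cannot be replaced by $cL$ for any $c>0$. In particular, some disorder is needed.

\subsection{The case of arbitrary $\delta$}

For fixed $\delta\geq0$, let $Y=H+\delta\Xi-z$ act on all of $\Z^d$, and write $Y^\mu$ for $Y^\varphi$ with $\varphi(x)=\mu\cdot x$. This is a bounded operator with blocks $e^{\mu\cdot(x-y)}Y(x,y)$.

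\begin{definition}
For $\eps>0$, set
\[
R_\delta^\eps(z,\mu)=\tfrac12\,\E\Tr\Bigl[\log\bigl((Y^\mu)^*Y^\mu+\eps^2\bigr)(0,0)\Bigr],
\]
where the trace is that of the $q\times q$ block at the origin. Then define
\[
R_\delta=\lim_{\eps\to0^+}R^\eps_\delta,\qquad \Phi_\delta(z)=\inf_{\mu\in\R^d}R_\delta(z,\mu),\qquad\nu_\delta=\frac1{2\pi q}\Delta\Phi_\delta .
\]
\end{definition}

Thus $R_\delta$ is the logarithm of the Fuglede--Kadison determinant of $Y^\mu$. By the Fourier transform, it agrees with \eqref{ronkin} when $\delta=0$.

\begin{theorem}[Disorder of fixed strength]\label{fixed}
For every $\delta>0$, $\nu_\delta$ is a probability measure, and the empirical eigenvalue distribution of $(H+\delta\Xi)_{\Omega_L}$ converges weakly to $\nu_\delta$, in probability.
\end{theorem}

The limit is again independent of $\Omega$. The proof uses the disorder only near the boundary, and so it also applies to an operator with a perfectly clean interior.

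\begin{theorem}[Disorder near the boundary]\label{boundary}
Let $d\geq2$, let $\Omega$ be convex, and fix $\delta>0$. There is a sequence $w_L=o(L)$ with the following property. If $U_L\subset\Omega_L$ has $o(L^d)$ sites and contains all sites of $\Omega_L$ within distance $w_L$ of the boundary of $L\Omega$, then the empirical eigenvalue distribution of $(H+\delta\Xi\one_{U_L})_{\Omega_L}$ converges weakly to $\nu_0$, in probability.
\end{theorem}

We do not prove the amoeba formula for generic shapes with no disorder at all, nor for a disordered layer of bounded thickness.

\begin{remark}
Several ingredients come from other sources. The bound \eqref{introLower} is in the spirit of the capacity inequalities for stable polynomials of Gurvits \cite{Gur} and Anari and Oveis Gharan \cite{AOG}, and \eqref{introPDE} rests on results of Lieb and Sokal \cite{LS} and Br\"and\'en \cite{Bra}. We remove the auxiliary noise by a fractional moment bound of the kind used by Aizenman and Molchanov \cite{AM}. The treatment of gauges is modeled on the variational principle for dimers \cite{CKP,KOS}, where the Ronkin function is the free energy. Han and Song \cite{HS} recently used second moments of determinants to prove the circular law for doubly stochastic variance profiles; in that setting, no infimum over twists appears in the limit.
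\end{remark}

\section{Preliminaries}

\subsection{Notation}

Distances are measured in the maximum norm. Fix an integer $r\geq1$ such that $h_k=0$ for $|k|>r$. For finite $\Lambda\subset\Z^d$, put
\[
\Lambda^t=\{x\in\Lambda:\dist(x,\Z^d\setminus\Lambda)>t\},\qquad\partial\Lambda=\Lambda\setminus\Lambda^r .
\]
For a gauge $\varphi$, the vector $\nabla\varphi(x)$ has components $\varphi(x+e_i)-\varphi(x)$. For a function $\psi$ on $\R^d$, we put $\psi_L(x)=L\psi(x/L)$. We always write $n=|\Omega_L|$.

The disorder strengths are bounded, so the spectra of all compressions of our operators lie in a compact subset of an open disk $D$, which we may take as large as we like. We take $z\in D$. Constants $C$ and $c>0$ do not depend on $L$, $z$, the regularization, or the gauge. For a function of $z$, possibly random, ``$o(1)$'' means that it tends to zero in measure for the product of the probability measure and Lebesgue measure on $D$. Since the logarithm is locally square integrable, an $N\times N$ matrix $M$ with spectrum in $D$ satisfies
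\begin{equation}\label{L2}
\bigl\|\log|\det(M-z)|\bigr\|_{L^2(D)}\leq CN .
\end{equation}

\subsection{The regularized log potential}

Let $Y$ be $H$ plus a block-diagonal operator and let $\Lambda$ be finite. The rows and columns of $Y_\Lambda$ are indexed by $\Lambda\times\{1,\dots,q\}$. For index sets $I$ and $J$ of equal size, let $m(I,J)$ be the determinant of $Y_\Lambda$ with the rows $I$ and columns $J$ deleted. The empty determinant is $1$. Expanding in the diagonal entries gives
\begin{equation}\label{Pdef}
P(u,v):=\det\begin{pmatrix}\diag u&Y_\Lambda\\-Y_\Lambda^*&\diag v\end{pmatrix}=\sum_{|I|=|J|}u^Iv^J|m(I,J)|^2,
\end{equation}
where $u^I=\prod_{i\in I}u_i$. A function of the site will be regarded as a function of the index.

\begin{definition}
For a gauge $\varphi$ and a function $\eps:\Lambda\to[0,\infty)$, define
\begin{equation}\label{Sdef}
S_\Lambda(\varphi,\eps)=\log P(\eps e^{-2\varphi},\eps e^{2\varphi})=\log\det\begin{pmatrix}\eps&Y^\varphi_\Lambda\\-(Y^\varphi_\Lambda)^*&\eps\end{pmatrix}.
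\end{equation}
We write $S_\Lambda(Y;\varphi,\eps)$ when the operator must be specified. We also define
\[
G_\Lambda(\varphi)=S_\Lambda(\varphi,\one_{\partial\Lambda}).
\]
\end{definition}

The two expressions in \eqref{Sdef} agree by \eqref{Pdef}. For constant $\eps$, they give the function in the introduction. The function $G_\Lambda$ involves only deletions at the boundary, and so it depends only on the boundary values of $\varphi$.

\begin{lemma}\label{basic}
The following properties hold.
\begin{enumerate}
\item $S_\Lambda$ is nondecreasing in $\eps$ and is at least $\log|\det Y_\Lambda|^2$. It is unchanged by adding a constant to $\varphi$, and it is jointly convex in $(\varphi,\log\eps)$ when the zero set of $\eps$ is fixed.
\item If $\eps\leq\eps'$ have the same zero set, then
\[
S_\Lambda(\varphi',\eps')\leq S_\Lambda(\varphi,\eps)+2q\sum_{x:\,\eps(x)>0}\Bigl(|\varphi'(x)-\varphi(x)|+\log\frac{\eps'(x)}{\eps(x)}\Bigr).
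\]
\item If $\Lambda_1,\dots,\Lambda_k\subset\Lambda$ are at mutual distance greater than $r$, then
\[
S_\Lambda(\varphi,\eps)\geq\sum_jS_{\Lambda_j}(\varphi,\eps)+2q\sum_{x\in\Lambda\setminus\bigcup\Lambda_j}\log\eps(x).
\]
\item Let $E$ be a matrix on $\Lambda$ such that $E(x,y)=0$ unless $\eps(x),\eps(y)\geq\eps_0>0$. Then
\[
S_\Lambda(Y+E;\varphi,\eps)\leq S_\Lambda(Y;\varphi,\eps)+2\rank(E)\log\bigl(1+\|E^\varphi\|/\eps_0\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Points (1) and (2) can be read off from \eqref{Pdef}. For Point (3), keep only the terms in which $I$ and $J$ contain all indices outside $\bigcup\Lambda_j$ and have equal size within each $\Lambda_j$. These minors factor.

For Point (4), we may assume by continuity that $\eps>0$ everywhere. The matrix in \eqref{Sdef} is $\eps^{1/2}(1+A)\eps^{1/2}$ with $A$ skew-Hermitian, so $\|(1+A)^{-1}\|\leq1$. Adding $E$ changes $A$ by a matrix $B$ of rank at most $2\rank(E)$ and norm at most $\|E^\varphi\|/\eps_0$. The determinant is multiplied by $\det(1+(1+A)^{-1}B)$, whose modulus is at most $(1+\|B\|)^{\rank B}$.
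\end{proof}

By Points (1) and (2), for a constant $\eps\in(0,1]$ we have
\begin{equation}\label{SG}
S_\Lambda(\varphi,\eps)\geq S_\Lambda(\varphi,\eps\one_{\partial\Lambda})\geq G_\Lambda(\varphi)-2q|\partial\Lambda|\log(1/\eps).
\end{equation}

Next, suppose $\Lambda$ is a disjoint union of sets $\Lambda_j$, and let $\eps\in[0,1]$ be constant. Raise the regularization to $1$ on $\bigcup\partial\Lambda_j$, which contains $\partial\Lambda$. Then apply Point (4) to the matrix of couplings between different $\Lambda_j$. For a linear gauge $\mu$, this gives
\begin{equation}\label{subadd}
S_\Lambda(\mu,\eps\vee\one_{\partial\Lambda})\leq\sum_jS_{\Lambda_j}(\mu,\eps\vee\one_{\partial\Lambda_j})+C(1+|\mu|)\sum_j|\partial\Lambda_j| .
\end{equation}

\subsection{The infinite-volume limit}

In this subsection, $Y=H+\delta\Xi-z$, with $\delta\geq0$ and $z$ fixed.

\begin{lemma}\label{lln}
Let $W\subset\R^d$ be bounded with boundary of measure zero, let $\psi\in C^2(\R^d)$, and let $\eps>0$ be constant. Then, in mean,
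\[
L^{-d}S_{W_L}(\psi_L,\eps)\longrightarrow2\int_WR^\eps_\delta(z,\nabla\psi(y))\,dy .
\]
In particular, $R_\delta^\eps$ and $R_\delta$ are convex in $\mu$.
\end{lemma}

\begin{proof}
The matrices $X=Y^{\psi_L}_{W_L}$ are uniformly bounded. By uniform polynomial approximation of $\log(t+\eps^2)$, it is enough to prove the corresponding statement for $\Tr(X^*X)^j$. All but $o(L^d)$ sites $x\in W_L$ are farther than $2jr$ from the complement. At such a site, the diagonal block of $(X^*X)^j$ is within $O(1/L)$ of that of $((Y^\mu)^*Y^\mu)^j$, with $\mu=\nabla\psi(x/L)$. The latter blocks are bounded, they are independent at distances greater than $4jr$, and their expectations are continuous functions of $\mu$. The claim follows from the law of large numbers and the convergence of Riemann sums. Convexity passes to the limit from Lemma \ref{basic}(1).
\end{proof}

The next result says that the full Fuglede--Kadison determinant is already visible in the minors obtained by deletions at the boundary.

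\begin{prop}\label{szego}
If $Q$ is a lattice cube of side $\ell$, then
\[
\E\,G_Q(\mu)\geq2\ell^dR_\delta(z,\mu)-C(1+|\mu|)\ell^{d-1}.
\]
\end{prop}

\begin{proof}
Tile a cube of side $N\ell$ by translates of $Q$ and apply \eqref{subadd} with $\eps\in(0,1]$. Take expectations and let $N\to\infty$. By Lemma \ref{lln},
\[
2\ell^dR^\eps_\delta(z,\mu)\leq\E\,S_Q(\mu,\eps\vee\one_{\partial Q})+C(1+|\mu|)\ell^{d-1}.
\]
Now let $\eps$ decrease to $0$ and use monotone convergence.
\end{proof}

\subsection{From log potentials to eigenvalues}

\begin{prop}\label{reduction}
Fix $\delta\geq0$ and let $M_L=(H+\delta\Xi)_{\Omega_L}+E_L$. Assume that $E_L$ is block diagonal and uniformly bounded, and that $\|E_L\|\rank(E_L)$ is at most a deterministic $o(n)$. Then $\Phi_\delta$ is finite almost everywhere. If
\begin{equation}\label{goal}
n^{-1}\log|\det(M_L-z)|\geq\Phi_\delta(z)-o(1),
\end{equation}
then $\nu_\delta$ is a probability measure and the empirical eigenvalue distribution of $M_L$ converges weakly to $\nu_\delta$, in probability.
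\end{prop}

\begin{proof}
Let $g_L(z)$ be the left side of \eqref{goal}. Since $E_L^\mu=E_L$, Lemmas \ref{basic} and \ref{lln} give $g_L(z)\leq R^\eps_\delta(z,\mu)+o(1)$ for every $\mu$ and every $\eps>0$. The infimum of these continuous functions of $z$ is $\Phi_\delta$. By \eqref{L2}, $g_L$ is bounded in $L^2(D)$, so $\Phi_\delta$ cannot equal $-\infty$ on a set of positive measure. Hence $g_L\leq\Phi_\delta+o(1)$.

With \eqref{goal}, we have convergence in measure, and \eqref{L2} then gives $\E\|g_L-\Phi_\delta\|_{L^1(D)}\to0$. The empirical eigenvalue distribution is $\Delta g_L/(2\pi q)$ and is supported in a fixed compact subset of $D$. We conclude by integrating against smooth test functions. Outside the spectra of all compressions, the same upper bound is attained: there $g_L$ and its limit are harmonic, as we now check for $\Phi_\delta$. Indeed, if $|z|$ is large, then each twist of small size leaves $Y^\mu/(-z)$ within distance less than $1$ of the identity. The power series for the logarithm then shows that $R_\delta(z,\mu)$ is independent of $\mu$ near $0$ and harmonic in $z$. By convexity it equals $\Phi_\delta(z)$. Taking $D$ large enough, we see that $\nu_\delta$ has no mass outside $D$.
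\end{proof}

It remains to prove \eqref{goal} in the setting of each theorem.

\section{The PDE method}

Throughout this section, $U\subset\Lambda$ are finite sets of sites. The main result is the precise form of \eqref{introLower}.

\begin{theorem}\label{lower}
Let $Y=H-z+\delta\Xi\one_U$, with $\delta>0$. For all $\gamma\in(0,1]$ and $s>0$, with probability at least $1-e^{-s}$,
\[
\log|\det Y_\Lambda|^2\geq\inf_\varphi S_\Lambda(Y;\varphi,\gamma^2\delta\one_U)-C\gamma^\kappa|U|-2s/\kappa .
\]
The constant $C$ depends only on $q$, $K$, and $\kappa$.
\end{theorem}

\subsection{The PDE and its characteristic curves}

For now, we regard $Y$ as deterministic. Let $\mathcal E$ be the set of pairs of indices $(i,j)$ belonging to one and the same site of $U$. Define
\begin{equation}\label{Zdef}
Z(t,u,v)=\prod_{(i,j)\in\mathcal E}\Bigl(1+t\frac{\partial^2}{\partial u_i\partial v_j}\Bigr)P(u,v),\qquad t\geq0 .
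\end{equation}
This is the expectation of $P$ after independent centered noise of variance $t$ is added to the entries in $\mathcal E$, although we will not use that interpretation. Since $P$ is affine in each variable, the product in \eqref{Zdef} acts as an exponential, and
\begin{equation}\label{linear}
\frac{\partial Z}{\partial t}=\sum_{(i,j)\in\mathcal E}\frac{\partial^2Z}{\partial u_i\partial v_j}.
\end{equation}

Recall that a polynomial is \emph{stable} if it does not vanish when all its variables are in the open upper half plane. We use two facts about polynomials that are affine in each variable.
\begin{itemize}
\item If $f(x)+wg(x)$ is stable in $(x,w)$, then $f-\partial_jg$ is stable or zero. This is the Lieb--Sokal lemma \cite{LS}, in the form given in \cite[Lemma 2.1]{BB}.
\item If $f$ is stable with real coefficients, then $\partial_if\,\partial_jf\geq f\,\partial_i\partial_jf$ at every real point \cite[Theorem 5.6]{Bra}.
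\end{itemize}

\begin{prop}\label{pde}
At every real point $(u,v)$ where $Z>0$, the function $\mathcal S=\log Z$ satisfies
\begin{equation}\label{HJ}
\frac{\partial\mathcal S}{\partial t}\geq\sum_{(i,j)\in\mathcal E}\frac{\partial\mathcal S}{\partial u_i}\frac{\partial\mathcal S}{\partial v_j}.
\end{equation}
\end{prop}

\begin{proof}
Up to sign, $P(u,-v)$ is the determinant of $\diag(u,v)$ plus a Hermitian matrix. It is therefore stable. If $f$ is stable and affine in each variable, then $f+wt\,\partial_if$ is $f$ with $x_i$ replaced by $x_i+tw$, which is stable. By the first fact, $f-t\,\partial_i\partial_jf$ is stable or zero. Thus $Z(t,u,-v)$ is stable; it is not zero because its top coefficient is $\pm1$. The second fact, after the change of sign in $v$, gives
\[
Z\,\frac{\partial^2Z}{\partial u_i\partial v_j}\geq\frac{\partial Z}{\partial u_i}\frac{\partial Z}{\partial v_j}.
\]
Insert this into \eqref{linear} and divide by $Z^2$.
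\end{proof}

\begin{prop}\label{char}
For all constants $T,\eps>0$,
\[
\log Z(T,0,0)\geq\inf_\varphi S_\Lambda(\varphi,\eps\one_U)-|U|\,\eps^2/T .
\]
\end{prop}

\begin{proof}
We may assume the right side is finite. Since all coefficients are non-negative, $Z$ is then positive whenever $u$ and $v$ are positive on $U$ and zero elsewhere. Put $a=\eps/T$. We follow a curve backward in time, of the form
\[
t=T-\sigma,\qquad u=a\sigma e^{-2\varphi(\sigma)}\one_U,\qquad v=a\sigma e^{2\varphi(\sigma)}\one_U .
\]
For $x\in U$, define momenta by summing over the $q$ indices at $x$:
\[
p_x=\sum_iu_i\frac{\partial\mathcal S}{\partial u_i},\qquad p_x'=\sum_jv_j\frac{\partial\mathcal S}{\partial v_j}.
\]
Both lie in $[0,q]$. Fix $\sigma_0\in(0,T)$ and let $\varphi$ solve
\[
\frac{d\varphi_x}{d\sigma}=\frac{p_x-p_x'}{8a^2\sigma^2},\qquad\varphi(\sigma_0)=0 .
\]
The right side is smooth and bounded on $[\sigma_0,T]$, so the solution exists up to $\sigma=T$. Along the curve, \eqref{HJ} gives
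\begin{align*}
\frac{d\mathcal S}{d\sigma}&\leq\sum_{x\in U}\Bigl[-\frac{p_xp_x'}{a^2\sigma^2}+\frac{p_x+p_x'}{\sigma}-\frac{(p_x-p_x')^2}{4a^2\sigma^2}\Bigr]\\
&=\sum_{x\in U}\Bigl[\frac{p_x+p_x'}{\sigma}-\frac{(p_x+p_x')^2}{4a^2\sigma^2}\Bigr]\leq|U|a^2 .
\end{align*}
At $\sigma=T$, the value of $\mathcal S$ is $S_\Lambda(\varphi(T),\eps\one_U)$. Hence
\[
\inf_\varphi S_\Lambda(\varphi,\eps\one_U)\leq\log Z(T-\sigma_0,a\sigma_0\one_U,a\sigma_0\one_U)+|U|a^2T .
\]
Letting $\sigma_0\to0$ completes the proof.
\end{proof}

\subsection{Removing the auxiliary noise}

\begin{proof}[Proof of Theorem \ref{lower}]
Regard $f=\det Y_\Lambda$ as a function of the entries in $\mathcal E$; it is affine in each of them. For $F\subset\mathcal E$, let $\partial_Ff$ be the mixed derivative in the entries in $F$. It is $\pm m(I,J)$ if the pairs in $F$ match a set $I$ of rows bijectively with a set $J$ of columns, and it is zero otherwise. Thus
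\[
Z(T,0,0)=\sum_{F\subset\mathcal E}T^{|F|}|\partial_Ff|^2 .
\]

List $F$ as $e_1,\dots,e_k$ and put $f_j=\partial_{e_1}\cdots\partial_{e_j}f$, with $f_0=f$. Then $f_{j-1}=\delta\xi_{e_j}f_j+g_j$, where $f_j$ and $g_j$ do not depend on $\xi_{e_1},\dots,\xi_{e_j}$. The average of $|f_{j-1}|^{-\kappa}$ over $\xi_{e_j}$ is therefore at most $K\delta^{-\kappa}|f_j|^{-\kappa}$. Applying this for $j=1,\dots,k$ in turn, with the convention $0/0=0$, we obtain
\[
\E\,|\partial_Ff/f|^\kappa\leq(K\delta^{-\kappa})^{|F|}.
\]
Take $T=\gamma^2\delta^2$. Since $t\mapsto t^{\kappa/2}$ is subadditive,
\[
\E\bigl(Z(T,0,0)/|f|^2\bigr)^{\kappa/2}\leq\sum_F(K\gamma^\kappa)^{|F|}\leq\exp\bigl(q^2K\gamma^\kappa|U|\bigr).
\]
By Markov's inequality, with probability at least $1-e^{-s}$,
\[
\log Z(T,0,0)\leq\log|f|^2+(2/\kappa)\bigl(q^2K\gamma^\kappa|U|+s\bigr).
\]
Now apply Proposition \ref{char} with $\eps=\gamma^2\delta$, so that $\eps^2/T=\gamma^2\leq\gamma^\kappa$.
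\end{proof}

\subsection{A first bound on the gauge}

The following lemma shows that a gauge competing for the infimum cannot be too rough.

\begin{lemma}\label{coercive}
There are constants $r_0$, $c$, and $C$, depending only on $H$, with the following property. If $Y-H$ is block diagonal and $\eps\in(0,1]$ is constant, then
\[
S_\Lambda(\varphi,\eps\one_U)\geq c\sum_{x\in U^{r_0}}|\nabla\varphi(x)|+\log|\det Y_{\Lambda\setminus U}|^2-C\bigl(1+\log(1/\eps)\bigr)|U| .
\]
\end{lemma}

\begin{proof}
Fix $k\neq0$ and a nonzero entry $\eta$ of $h_k$. Consider those $x\in U^{2r}$ that lie in a given coset of $3r\Z^d$ and satisfy $\varphi(x)>\varphi(x-k)$. The pairs $\{x,x-k\}$ and the set $\Lambda\setminus U$ are at mutual distance greater than $r$. On each pair, $Y^\varphi$ has a $1\times1$ minor equal to $\eta e^{\varphi(x)-\varphi(x-k)}$. Apply Lemma \ref{basic}(3) and average over the cosets. This gives the claimed inequality with $\sum_{x\in U^{2r}}(\varphi(x)-\varphi(x-k))_+$ in place of the gradient sum.

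Now average over $k$. By Assumption \ref{standing}(1), each of the vectors $\pm e_i$ is a sum of such vectors $k$. Hence $|\nabla\varphi(x)|$ is at most a sum of boundedly many of these positive parts, taken at sites within a bounded distance of $x$.
\end{proof}

\section{The case $\delta\to0$}

\subsection{Statement of results}

We deduce Theorem \ref{weak} from a deterministic estimate for the clean operator. Until Section \ref{weakproof.sec}, we take $Y=H-z$ and $\Lambda=\Omega_L$.

\begin{theorem}\label{clean}
Let $\eps=e^{-\lambda}$, where $\lambda=\lambda_L\geq1$. Assume either that $\lambda=o(\sqrt L)$, or that $\lambda=o(L)$ and the polytope condition of Theorem \ref{weak} holds. Then
\[
n^{-1}\inf_\varphi S_\Lambda(\varphi,\eps)\geq2\Phi_0(z)-o(1).
\]
\end{theorem}

\subsection{Smoothing and tiling}

Define
\[
\|\nabla\psi\|_t=\frac1n\sum_{x\in\Lambda^t}|\nabla\psi(x)|,\qquad A_m\psi(x)=m^{-d}\sum_{w\in\{0,\dots,m-1\}^d}\psi(x+w).
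\]

\begin{lemma}\label{tiling}
Let $\chi$ be a convex combination of the translates $\varphi(\cdot+w)$, $|w|\leq t$, with weights independent of $\varphi$ and $z$. For integers $\ell,m\geq1$, put $\psi=A_m\chi$, $t'=t+\ell+m$, and $\vartheta=\ell^d/(\ell+r)^d$. Then
\[
\frac{S_\Lambda(\varphi,\eps)}n\geq\frac{2\vartheta}n\sum_{x\in\Lambda^{t'}}R_0(z,\nabla\psi(x))-C\Bigl(\frac1\ell+\frac\ell m\Bigr)\|\nabla\chi\|_t-\frac{C\lambda}\ell-b(z),
\]
where $b\geq0$ does not depend on $\varphi$ and $\int_Db\leq C\bigl(1-\vartheta|\Lambda^{t'}|/n\bigr)$.
\end{lemma}

\begin{proof}
Write $\psi=\sum_w\pi(w)\varphi(\cdot+w)$, where $\pi$ is a probability measure on $\{|w|<t+m\}$. Let $Q=\{0,\dots,\ell-1\}^d$. Fix $w$ and a coset $\mathcal C$ of $(\ell+r)\Z^d$. The cubes $Q+x+w$, for $x\in\mathcal C\cap\Lambda^{t'}$, lie in $\Lambda$ and are at mutual distance greater than $r$. Let $\Lambda'$ be the set of sites of $\Lambda$ farther than $r$ from all these cubes. At most $Cn/\ell$ sites belong neither to a cube nor to $\Lambda'$. By Lemma \ref{basic}(3), \eqref{SG}, and translation invariance,
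\[
S_\Lambda(\varphi,\eps)\geq\sum_{x\in\mathcal C\cap\Lambda^{t'}}G_Q\bigl(\varphi(\cdot+x+w)\bigr)+\log|\det Y_{\Lambda'}|^2-C\lambda n/\ell .
\]

Average over $w$ with respect to $\pi$, and uniformly over $\mathcal C$. Define $nb(z)$ to be the average of $\bigl|\log|\det Y_{\Lambda'}|^2\bigr|$. The average of $|\Lambda'|$ is at most $n-\vartheta|\Lambda^{t'}|$, so \eqref{L2} gives the bound on $\int_Db$. Since $G_Q$ is convex,
\begin{equation}\label{tile1}
S_\Lambda(\varphi,\eps)\geq(\ell+r)^{-d}\sum_{x\in\Lambda^{t'}}G_Q\bigl(\psi(\cdot+x)\bigr)-C\lambda n/\ell-nb(z).
\end{equation}

Next, compare $\psi(\cdot+x)$ with its affine approximation. By Lemma \ref{basic}(2) and Proposition \ref{szego} with $\delta=0$,
\begin{multline}\label{tile2}
G_Q\bigl(\psi(\cdot+x)\bigr)\geq2\ell^dR_0(z,\nabla\psi(x))-C\bigl(1+|\nabla\psi(x)|\bigr)\ell^{d-1}\\
-2q\sum_{y\in\partial Q}\bigl|\psi(x+y)-\psi(x)-y\cdot\nabla\psi(x)\bigr| .
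\end{multline}
Following a monotone lattice path from $0$ to $y$, we can write the expression inside the last absolute value as a sum of at most $C\ell^2$ second differences of $\psi$ at points $x+y'$, with $y'\in Q$. A first difference of the kernel of $A_m$ has $\ell^1$ norm $2/m$. The sum of any one of these second differences in absolute value over $x\in\Lambda^{t'}$ is therefore at most $Cn\|\nabla\chi\|_t/m$. Also $\|\nabla\psi\|_{t'}\leq\|\nabla\chi\|_t$. Inserting \eqref{tile2} into \eqref{tile1} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clean}]
Since $S_\Lambda(0,\eps)\leq Cn$, we need only consider gauges with $S_\Lambda(\varphi,\eps)\leq Cn$. For these, Lemma \ref{coercive} with $U=\Lambda$ gives
\begin{equation}\label{rough}
\|\nabla\varphi\|_{r_0}\leq C\lambda .
\end{equation}

Suppose first that $\lambda=o(\sqrt L)$. Apply Lemma \ref{tiling} with $\chi=\varphi$, $t=r_0$, $\ell=\lceil\sqrt L\rceil$, and $m$ chosen so that $\lambda\sqrt L=o(m)$ and $m=o(L)$. Then $\vartheta|\Lambda^{t'}|/n\to1$ and all the error terms are $o(1)$. Since $R_0\geq\Phi_0$, we are done in this case.

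In the second case, we improve \eqref{rough} one scale at a time. Let $c_k(z)$ be the coefficient of $\beta^k$ in $\det(h(\beta)-z)$. For each vertex $k$ of the Newton polytope, we have the standard inequality $R_0(z,\mu)\geq\log|c_k(z)|+k\cdot\mu$; see \cite{PR}. It suffices to work on a compact set of $z$ that avoids the finitely many zeros of these $c_k$, and we now let constants depend on this set. The polytope condition then gives
\begin{equation}\label{growth}
R_0(z,\mu)\geq c|\mu|-C .
\end{equation}

Let $N$ be a large integer. Set $\psi_0=\varphi$ and $t_0=r_0$, and for $j\geq1$ define
\[
\ell_j=2^jN,\quad m_j=N\ell_j,\quad\psi_j=A_{m_j}\psi_{j-1},\quad t_j=t_{j-1}+\ell_j+m_j .
\]
Put $a_j=\|\nabla\psi_j\|_{t_j}$. Lemma \ref{tiling} and \eqref{growth} give
\[
a_j\leq(C/N)\,a_{j-1}+C\bigl(1+\lambda/\ell_j+b_j(z)\bigr),\qquad\int_Db_j\leq C,
\]
with $C$ independent of $N$. Fix $N$ so that $C/N\leq1/4$. Let $J\geq1$ be the first index with $\ell_J\geq\lambda$. Then $4^{-J}a_0\leq C$ by \eqref{rough}, and $4^{j-J}\lambda/\ell_j\leq2^{j-J}$. Iterating, we find
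\[
a_J\leq C\bigl(1+b^*(z)\bigr),\qquad b^*=\sum_{j=1}^J4^{j-J}b_j,\qquad\int_Db^*\leq C .
\]
Moreover, $t_J\leq C\lambda=o(L)$.

Finally, apply Lemma \ref{tiling} with $\chi=\psi_J$ and $t=t_J$, choosing $\ell$ and $m$ so that $\lambda=o(\ell)$, $\ell=o(m)$, and $m=o(L)$. Once again $\vartheta|\Lambda^{t'}|/n\to1$, and the error terms are $o(1)$, uniformly in $\varphi$.
\end{proof}

\subsection{The limiting eigenvalue distribution}\label{weakproof.sec}

\begin{proof}[Proof of Theorem \ref{weak}]
Let $Y=H+\delta_L\Xi-z$ and $\Lambda=\Omega_L$. Fix $\gamma,\alpha\in(0,1)$, and put $\eps=\gamma^2\delta_L$ and $\eps'=\eps^{1-\alpha}$. By joint convexity, every gauge satisfies
\[
S_\Lambda\bigl(Y;(1-\alpha)\varphi,\eps'\bigr)\leq(1-\alpha)S_\Lambda(Y;\varphi,\eps)+\alpha S_\Lambda(Y;0,1),
\]
and the last term is at most $C\alpha n$. The disorder commutes with every gauge, and $\delta_L/\eps'\to0$. By Lemma \ref{basic}(4), replacing $Y$ by $H-z$ on the left side costs $o(n)$, uniformly in $\varphi$. Theorem \ref{clean} applies to $\eps'$, and so
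\[
(1-\alpha)\,n^{-1}\inf_\varphi S_\Lambda(Y;\varphi,\eps)\geq2\Phi_0(z)-C\alpha-o(1).
\]
Now use Theorem \ref{lower} with $U=\Lambda$ and $s=\sqrt n$. Since $\alpha$ and $\gamma$ are arbitrary, we obtain \eqref{goal}. Proposition \ref{reduction}, with $\delta=0$ and $E_L=\delta_L\Xi_{\Omega_L}$, completes the proof.
\end{proof}

\subsection{Exponentially small disorder}\label{sharp.sec}

\begin{prop}
For every $d\geq1$ and $c>0$, there is a symbol satisfying Assumption \ref{standing} and the polytope condition for which the conclusion of Theorem \ref{weak} fails whenever $\Omega=(0,1)^d$ and $0\leq\delta_L\leq e^{-cL}$.
\end{prop}

\begin{proof}
Choose $g$ with $0<2g<c$, and let $h=\diag(h_+,h_-)$, where
\[
h_\pm(\beta)=e^{\pm g}\beta_1+e^{\mp g}\beta_1^{-1}+\sum_{j\geq2}(\beta_j+\beta_j^{-1}).
\]
Both hypotheses clearly hold. Conjugation by $\diag(e^{-gx_1},e^{gx_1})$ makes $H$ self-adjoint and leaves a perturbation of norm at most $C\delta_Le^{2gL}\to0$. Thus all eigenvalues approach the real axis.

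On the other hand, $h_-(\beta)=h_+(\beta^{-1})$, so the convex function $R_0(z,\cdot)$ is even and is minimized at $0$. Hence $\nu_0$ is the distribution of $h_+(e^{i\theta})$. Its imaginary part is $2\sinh g\,\sin\theta_1$, so $\nu_0(\R)=0$.
\end{proof}

\section{The general $\delta$ case}

\subsection{Statement of results}

In this section, $Y=H+\delta\Xi-z$ with $\delta\geq0$ fixed. When $\delta>0$, the operator is translation invariant only in law, and the optimal gauge depends on the disorder. We can therefore no longer smooth the gauge by convexity. Instead, we use a single large region, with deletions only at its boundary.

\begin{theorem}\label{layer}
Let $U\subset\Omega$ be a connected open set such that $\Omega\setminus U$ is compact, possibly empty. For every fixed $\eps\in(0,1]$,
\[
n^{-1}\inf_\varphi S_{\Omega_L}(\varphi,\eps\one_{U_L})\geq2\Phi_\delta(z)-o(1).
\]
\end{theorem}

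\subsection{Smooth gauges}

Fix $z$ with $\Phi_\delta(z)>-\infty$, and write $R(\mu)=R_\delta(z,\mu)$. This is a finite convex function.

\begin{prop}\label{touch}
Let $W$ be a finite union of closed cubes and let $\psi\in C^2(\R^d)$. Then
\[
\E\Bigl(2|W|\Phi_\delta(z)-L^{-d}G_{W_L}(\psi_L)\Bigr)_+\longrightarrow0 .
\]
The convergence is uniform over the translates $\psi(\cdot+y)$ with $y$ in a bounded set.
\end{prop}

The idea is that the upper bound for $G_{W_L}$ is attained at linear gauges. A convex function that touches a differentiable upper bound has the same tangent there.

\begin{proof}
By \eqref{SG} and Lemma \ref{lln}, letting $\eps\to0$ after $L\to\infty$, we have
\begin{equation}\label{upperG}
\E\Bigl(L^{-d}G_{W_L}(\psi_L)-2\int_WR(\nabla\psi)\Bigr)_+\longrightarrow0 .
\end{equation}
This holds for any bounded $W$ with boundary of measure zero. Let $B=[-N,N)^d$ contain $W$, with $N$ an integer. By \eqref{subadd} with $\eps=0$,
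\[
G_{W_L}(\mu)\geq G_{B_L}(\mu)-G_{(B\setminus W)_L}(\mu)-o(L^d).
\]
Take expectations, using Proposition \ref{szego} for $B_L$ and \eqref{upperG} for $B\setminus W$. We get $\liminf L^{-d}\,\E\,G_{W_L}(\mu)\geq2|W|R(\mu)$. Together with \eqref{upperG}, this shows that
\begin{equation}\label{linearG}
L^{-d}G_{W_L}(\mu)\longrightarrow2|W|R(\mu)\quad\text{in mean}.
\end{equation}

Now let $\mu$ be a point where $R$ is differentiable. For $t>0$, put $\psi^t(y)=(1+t)\mu\cdot y-t\psi(y)$. Convexity gives
\[
G_{W_L}(\psi_L)\geq\frac{(1+t)G_{W_L}(\mu)-G_{W_L}(\psi^t_L)}t .
\]
By \eqref{upperG} and \eqref{linearG}, up to an error tending to zero in mean, $L^{-d}G_{W_L}(\psi_L)$ is at least
\[
2\int_W\Bigl[R(\mu)+\frac{R(\mu)-R(\mu-t(\nabla\psi-\mu))}t\Bigr].
\]
As $t\to0$, this tends to $2|W|\bigl[R(\mu)+\nabla R(\mu)\cdot(\bar\mu-\mu)\bigr]$, where $\bar\mu$ is the mean of $\nabla\psi$ over $W$. Points of differentiability are dense and $\nabla R$ is locally bounded. Letting $\mu\to\bar\mu$, we obtain $2|W|R(\bar\mu)\geq2|W|\Phi_\delta(z)$.

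Finally, $|\partial W_L|=O(L^{d-1})$. By Lemma \ref{basic}(2), $L^{-d}G_{W_L}(\psi_L)$ is Lipschitz in $\psi$ for the supremum norm on $W$, uniformly in $L$. The translates form a precompact family for that norm, which gives the uniformity.
\end{proof}

\subsection{Arbitrary gauges}

\begin{proof}[Proof of Theorem \ref{layer}]
Write $\Lambda=\Omega_L$ and $F(\varphi)=S_\Lambda(\varphi,\eps\one_{U_L})$. Given $A>0$, \eqref{L2} shows that
\begin{equation}\label{goodset}
\log|\det Y_{\Lambda\setminus U_L}|^2\geq-An
\end{equation}
outside a set of product measure at most $C/A$. It is therefore enough to fix $A$, fix $z$ with $\Phi_\delta(z)>-\infty$, and prove the bound in probability on the event \eqref{goodset}. We need only consider gauges with $F(\varphi)\leq F(0)\leq Cn$. By Lemma \ref{coercive}, these satisfy
\begin{equation}\label{BV}
\sum_{x\in(U_L)^{r_0}}|\nabla\varphi(x)|\leq ML^d,
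\end{equation}
where $M$ depends on $A$ and $\eps$ but not on $L$.

Fix $\eta>0$. Choose a finite union of closed cubes $W\subset\Omega$ whose interior contains $\Omega\setminus U$ and such that $|\Omega\setminus W|<\eta$. The topological boundary of $W$ is a compact subset of the connected open set $U$. For some $\rho>0$, its $3\rho$-neighborhood therefore lies in a connected Lipschitz domain $O$ with $\overline O\subset U$.

Let $w\in\Z^d$ with $|w|\leq\rho L$. For large $L$, the set $W_L+w$ lies in $\Lambda$, and both its boundary and its complement in $\Lambda$ lie in $U_L$. By Lemma \ref{basic}(3) and \eqref{SG},
\begin{equation}\label{restrict}
F(\varphi)\geq G_{W_L+w}(\varphi)-2q\log(1/\eps)\,(\eta+o(1))L^d .
\end{equation}

By \eqref{BV}, the step functions $y\mapsto\varphi(\lfloor Ly\rfloor)/L$ have uniformly bounded total variation on $O$. Modulo constants, such functions form a precompact subset of $L^1(O)$, by the Poincar\'e inequality and the compact embedding of $BV(O)$ in $L^1(O)$ \cite[Chapter 3]{AFP}. Given $\eta'>0$, we can thus find $\psi^1,\dots,\psi^k\in C_c^\infty(\R^d)$, independent of $L$, with the following property. For large $L$ and every $\varphi$ satisfying \eqref{BV}, after adding a constant to $\varphi$, there is an index $j$ with
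\[
\sum_x|\varphi(x)-\psi^j_L(x)|\leq\eta'L^{d+1}.
\]
Here the sum is over those $x$ for which $x/L$ is within $2\rho$ of the boundary of $W$. These include all sites of all the sets $\partial(W_L+w)$.

A given site belongs to $\partial(W_L+w)$ for at most $|\partial W_L|=O(L^{d-1})$ values of $w$, and there are at least $(\rho L)^d$ values in all. By Lemma \ref{basic}(2), replacing $\varphi$ by $\psi^j_L$ in \eqref{restrict} costs at most $C_{W,\rho}\,\eta'L^d$ on average over $w$. Hence
\[
\frac{F(\varphi)}{L^d}\geq\min_j\operatorname*{avg}_{w}\frac{G_{W_L+w}(\psi^j_L)}{L^d}-C_{W,\rho}\,\eta'-2q\log(1/\eps)\,(\eta+o(1)).
\]
The right side does not depend on $\varphi$. By stationarity, $G_{W_L+w}(\psi^j_L)$ has the same law as $G_{W_L}$ evaluated at the gauge coming from $\psi^j(\cdot+w/L)$. Proposition \ref{touch} then shows that each of the $k$ averages is at least $2|W|\Phi_\delta(z)$, up to an error tending to zero in mean. Let $L\to\infty$, then $\eta'\to0$, and then $\eta\to0$. Since $n/L^d\to|\Omega|$, the theorem follows.
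\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
Fix $\gamma\in(0,1]$ with $\gamma^2\delta\leq1$. Apply Theorem \ref{lower} with disorder at all sites of $\Omega_L$ and $s=\sqrt n$. Then apply Theorem \ref{layer} with $U=\Omega$ and $\eps=\gamma^2\delta$. We obtain
\[
n^{-1}\log|\det Y_{\Omega_L}|^2\geq2\Phi_\delta(z)-C\gamma^\kappa-o(1).
\]
Since $\gamma$ is arbitrary, \eqref{goal} holds, and Proposition \ref{reduction} applies with $E_L=0$.
\end{proof}

\section{The case of boundary disorder}

Theorem \ref{layer} allows $\delta=0$ and requires regularization only near the boundary. This is what we need for our last result.

\begin{proof}[Proof of Theorem \ref{boundary}]
Since $\Omega$ is convex and $d\geq2$, the set of points of $\Omega$ at distance less than $\rho$ from its boundary is open and connected for every $\rho>0$, and its complement in $\Omega$ is compact. Apply Theorem \ref{layer} to this set, for the clean operator and $\eps=1$. Letting $\rho$ decrease to zero slowly enough with $L$, we find $w_L=o(L)$ such that
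\begin{equation}\label{thin}
n^{-1}\inf_\varphi S_{\Omega_L}(H-z;\varphi,\one_{U_L})\geq2\Phi_0(z)-o(1)
\end{equation}
when $U_L$ is the layer of thickness $w_L$. By monotonicity in $\eps$, the same bound holds for all larger sets $U_L$.

Now suppose also that $|U_L|=o(n)$, and let $Y=H-z+\delta\Xi\one_{U_L}$. By Lemma \ref{basic}, replacing $H-z$ by $Y$ and $\one_{U_L}$ by $\delta\one_{U_L}$ changes the potential in \eqref{thin} by $O(|U_L|)=o(n)$, uniformly in $\varphi$. Theorem \ref{lower}, with $\gamma=1$ and $s=\sqrt n$, then gives \eqref{goal}. The matrix $E_L=(\delta\Xi\one_{U_L})_{\Omega_L}$ is bounded and has rank $o(n)$, so Proposition \ref{reduction} for the clean operator completes the proof.
\end{proof}

\end{document}
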